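# Higher integrability of extremals: breakdown for quasiconvex and polyconvex integrands

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction · 2. Quasiconvex functions and laminates · 3. Differential inclusions for unbounded sets · 4. Proof of the flexibility results · 5. Proof of the regularity results · Appendix A. Quasiconvex extensions of linear growth

## 1. Introduction

This paper has two aims. The first is to show that two basic results of elliptic theory, the higher integrability of the gradient [Me] and the continuity of solutions in the plane [Mo], fail for the Euler–Lagrange systems of strongly quasiconvex integrals. We construct real-analytic integrands for which every Sobolev map of finite energy is a Hölder-small perturbation of a weak solution; see Theorem 1.3.

The second aim is to determine when polyconvexity restores higher integrability. Outside the range in which polyconvexity means convexity, it does so in exactly one case: quadratic growth and maps from the plane to the plane. See Theorem 1.5 and Corollary 1.6.

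### 1.1. Setting and main results

Throughout, $n,N\ge2$, $1<p<\infty$, and $\Omega\subset\mathbb R^n$ is a nonempty bounded open set. Matrices carry the Euclidean norm, and $\langle X\rangle=(1+|X|^2)^{1/2}$. A function $F\in C^2(\mathbb R^{N\times n})$ has *$p$-growth* if, for some $L$,

$$F(X)\ge L^{-1}\langle X\rangle^p,\qquad |D^jF(X)|\le L\langle X\rangle^{p-j}\quad (j=0,1,2).\tag{1.1}$$

It is *strongly quasiconvex* if $F-\gamma\langle\cdot\rangle^p$ is quasiconvex for some $\gamma>0$. *Strong polyconvexity* is defined in the same way. An *extremal* is a weak solution $u\in W^{1,p}(\Omega;\mathbb R^N)$ of

$$\operatorname{div}DF(\nabla u)=0.\tag{1.2}$$

For strongly quasiconvex $F$ of $p$-growth, this system is uniformly elliptic in the Legendre–Hadamard sense.

**Question 1.1.** Let $F$ have $p$-growth and be strongly quasiconvex, or even strongly polyconvex. Does every extremal belong to $W^{1,\bar p}_{\rm loc}$ for some $\bar p>p$? When $p=n$, is every extremal at least continuous?

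For minimizers both answers are positive [GG], and partial regularity holds as well [Ev]. In particular, the known singular minimizers, such as those in [ŠY] and [GT], all have higher integrability. For extremals, partial regularity was disproved by Müller and Šverák in the quasiconvex case and by Székelyhidi in the polyconvex case.

**Theorem 1.2** ([MŠ], [Sz]). *There is a smooth, strongly polyconvex function on $\mathbb R^{2\times2}$ with bounded second derivatives for which (1.2) has Lipschitz weak solutions that are nowhere $C^1$.*

These examples have been extended to weak local minimizers [KT], to all dimensions [MaS], and to more general systems [LY]. All these solutions are Lipschitz, so they leave Question 1.1 untouched.

For linear Legendre–Hadamard systems with merely measurable coefficients, the Caccioppoli inequality and higher integrability are known to fail [GS], [MŠ]. The unbounded gradients obtained for the $p$-Laplace equation in [CT] belong to solutions of infinite energy. In the positive direction, extremals which satisfy an additional Gårding inequality have better regularity [CK]. To our knowledge Question 1.1 has remained open for every $n,N\ge2$.

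Our first result says that extremals can be as irregular as arbitrary Sobolev maps. A set of matrices is called *locally finite* if its bounded subsets are finite.

**Theorem 1.3.** *Let $1<p\le s<\infty$. There are a real-analytic, strongly quasiconvex function $F$ of $p$-growth, a locally finite set $K\subset\mathbb R^{N\times n}$, and constants $\rho,C>0$ such that:*

- *$F$ is strongly polyconvex if $p>2$, and also if $p=2$ and $(n,N)\ne(2,2)$.*
- *$F(X)\ge F(Z)$ whenever $Z\in K$ and $|X-Z|\le\rho$. In particular, $DF=0$ on $K$.*
- *For all $\Omega$, $q\in[1,s]$, $v\in W^{1,q}(\Omega;\mathbb R^N)$, $\alpha\in(0,1)$ and $\varepsilon>0$, there is $u\in v+W_0^{1,q}(\Omega;\mathbb R^N)$ with*

$$\nabla u\in K\ \text{ a.e.},\qquad \|u-v\|_{C^\alpha(\overline\Omega)}\le\varepsilon,\qquad \int_\Omega|\nabla u|^q\le C\int_\Omega\langle\nabla v\rangle^q.\tag{1.3}$$

For $q\ge p$ these maps are extremals, since their stress $DF(\nabla u)$ vanishes. They are also *weak local minimizers*: no perturbation $\varphi$ with $\|\nabla\varphi\|_\infty\le\rho$ lowers the energy. Letting $\varepsilon\to0$ shows that they are sequentially weakly dense in every Dirichlet class.

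**Corollary 1.4.** *Let $F$ be as in Theorem 1.3 and let $q\in[p,s]$. Every class $v_0+W_0^{1,q}(\Omega;\mathbb R^N)$ with $v_0\in W^{1,q}$ contains an extremal $u$, which is a weak local minimizer, such that*

$$u\notin W^{1,\bar q}(B)\qquad\text{for every }\bar q>q\text{ and every ball }B\subset\Omega.$$

*If $q\le n$, then $u$ is essentially unbounded on every ball.*

For example, an analytic, strongly quasiconvex integrand on $\mathbb R^{2\times2}$ with bounded Hessian can have extremals in $W^{1,2}_0$ which are nowhere locally bounded. The same holds for a strongly polyconvex integrand on $\mathbb R^{3\times2}$.

The next theorem shows that the exception in the first item of Theorem 1.3 is necessary. It also shows that any counterexample has to oscillate at infinity.

**Theorem 1.5.** *Let $F$ satisfy (1.1), let $\gamma>0$, and assume one of the following:*

1. *$n=N=p=2$, and $F-\gamma\langle\cdot\rangle^2$ is polyconvex.*
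2. *$F-\gamma\langle\cdot\rangle^p$ is quasiconvex, and $\lim_{t\to\infty}t^{-p}F(tX)$ exists for every $X$.*

*Then every extremal belongs to $W^{1,\bar p}_{\rm loc}$ for some $\bar p=\bar p(n,N,p,L/\gamma)>p$. In particular, in case 1 every extremal is locally Hölder continuous.*

**Corollary 1.6.** *Higher integrability holds for all extremals of all strongly polyconvex integrands of $p$-growth on $\mathbb R^{N\times n}$ if and only if $p<2$ or $n=N=p=2$. For strongly quasiconvex integrands it fails for every $n,N\ge2$ and $p>1$.*

These results concern outer variations only. The maps in Corollary 1.4 have energy-momentum tensor $-F(\nabla u)\,\mathrm{Id}$, which is not divergence free. We make no claim that higher integrability fails for maps which are also critical under inner variations.

### 1.2. Strategy of the proof

We solve the inclusion $\nabla u\in K$, where $K$ consists of local minimum points of $F$. We only need $K$ to lie close to the support of a suitable laminate at every scale.

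**Definition 1.7.** Let $C_0\ge1$ and $\theta\in(0,1]$. A nonempty closed set $K\subset\mathbb R^{N\times n}$ is a *$(C_0,\theta)$-net* if every matrix $A$ is the barycenter of a laminate of finite order $\mu_A$ such that

$$|X|\le C_0\langle A\rangle,\qquad \operatorname{dist}(X,K)\le\theta\langle A\rangle\qquad\text{for all }X\in\operatorname{supp}\mu_A.$$

Theorem 3.1 shows that (1.3) can be achieved when $\theta$ is small in terms of $n$, $C_0$ and $s$. A matrix near $K$ is moved onto $K$ at the price of sending a small amount of mass to a larger scale, where the procedure is repeated.

This is a form of Faraco's staircase construction [Fa]; see also [AFS]. We use the observation of Kleiner, Müller, Székelyhidi and Xie [KMSX, Theorem 4.1] that errors need not stay in a bounded set if the construction can be restarted from every matrix. The strongly convergent iteration in Section 3 is also related to that of [KRW].

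The integrand is built in three stages.

- **Stage 1.** We construct a function with strict local minima near the vertices of a simplex whose edges have rank one. It is positive at these minima and negative near the origin. As in [Sz], the starting point is a maximum of polyaffine functions.
- **Stage 2.** We take the supremum of rescaled and slightly translated copies of this function. Its local minima form a net, and they persist under perturbation.
- **Stage 3.** We regularize the supremum, keeping its growth and convexity properties.

The model for Stage 1 is the pair of functions

$$\tfrac34-\det(X-\mathrm{Id}),\qquad \tfrac34+\det\big(X-\operatorname{diag}(-1,1)\big).$$

Each is critical at its own center. Both equal $\frac34$ at both centers and $-\frac14$ at the origin.

In Stage 2 the quadratic tails of the small copies must not cover the minima of the large copies. For $p>2$ the tails are negligible, and in the quasiconvex class they can be truncated. For polyconvex functions with $p=2$, we replace the segment by a triangle. This lowers the height of the tails from $1$ to $\frac12$, but requires a third row or column.

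Section 2 collects standard tools, and Section 3 treats nets. Theorem 1.3 and Corollary 1.4 are proved in Section 4, and Theorem 1.5 and Corollary 1.6 in Section 5. The truncation is carried out in Appendix A.

## 2. Quasiconvex functions and laminates

### 2.1. Basic definitions and tools

The following facts can be found in [Da, Chapter 5]. All functions are real-valued.

- **Quasiconvexity.** A continuous function $f$ is quasiconvex if $\int_Qf(A+\nabla\varphi)\ge f(A)$ for all $A$ and all Lipschitz maps $\varphi$ vanishing outside the unit cube $Q$. Such a function is rank-one convex, and rank-one convex functions are locally Lipschitz.
- **Polyconvexity.** A function is polyconvex if it is a convex function of the vector of all minors. Equivalently, it satisfies Jensen's inequality for the finite convex combinations that commute with all minors. Equivalently again, it is touched from below at every point by a polyaffine function, that is, an affine function of the minors [Da, Theorem 5.6]. Polyconvex functions are quasiconvex.
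- **Permanence.** Both classes contain the convex functions. Both are closed under nonnegative linear combinations, averages, pointwise finite suprema, and substitutions $X\mapsto tX+T$ with $t\in\mathbb R$.

### 2.2. Laminates

A *laminate of finite order* is a probability measure obtained from a Dirac mass by finitely many splittings. A splitting replaces all or part of an atom $\delta_A$ by $(1-t)\delta_{A'}+t\delta_{A''}$, where

$$A=(1-t)A'+tA'',\qquad 0\le t\le1,\qquad \operatorname{rank}(A'-A'')\le1.$$

Replacing an atom $\delta_A$ by a laminate of finite order with barycenter $A$ again gives a laminate of finite order.

**Lemma 2.1** ([MŠ, Lemma 3.2], [KMSX, Lemma 2.2]). *Let $\nu$ be a laminate of finite order with barycenter $A$, and let $Q$ be a cube. There are uniformly Lipschitz maps $\varphi_l$, vanishing outside $Q$, such that*

$$\frac1{|Q|}\int_Qf(A+\nabla\varphi_l)\longrightarrow\int f\,d\nu\qquad\text{for every continuous }f.$$

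## 3. Differential inclusions for unbounded sets

**Theorem 3.1.** *Given $C_0\ge1$ and $1\le s<\infty$, there are $\theta\in(0,1]$ and $C$, depending only on $n,C_0,s$, such that the third item of Theorem 1.3 holds for every $(C_0,\theta)$-net $K$.*

We set

$$C_1=2C_0(2C_0+7),\qquad C_2=(n+1)(2C_1)^s,\qquad \theta=(4nC_1^s)^{-1}.$$

Fix a $(C_0,\theta)$-net $K$ and $q\in[1,s]$. We measure the error by

$$e(X)=\operatorname{dist}(X,K)\langle X\rangle^{q-1},\qquad \mathcal E(U)=\int_\Omega e(U).$$

Definition 1.7 gives $\operatorname{dist}(X,K)\le(C_0+2)\langle X\rangle$. Hence

$$e(X)\le(C_0+2)\langle X\rangle^q,\qquad |e(X)-e(Y)|\le C(\langle X\rangle+\langle Y\rangle)^{q-1}|X-Y|.\tag{3.1}$$

By Hölder's inequality, $\mathcal E$ is Lipschitz on bounded subsets of $L^q(\Omega;\mathbb R^{N\times n})$.

### 3.1. One step of the staircase

**Lemma 3.2.** *Every matrix $A$ is the barycenter of a laminate of finite order $\nu$ with*

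$$\int e\,d\nu\le\tfrac14e(A),\qquad \int|X-A|^q\,d\nu(X)\le C_2\,e(A).$$

*Proof.* If $A\in K$, take $\nu=\delta_A$. Otherwise let $Z\in K$ be a nearest point to $A$, and put

$$d=|A-Z|,\qquad t=\frac{d}{(C_0+3)\langle A\rangle}\in(0,1).$$

Let $A_j$ be obtained from $A$ by replacing its first $j$ columns by those of $Z$. Thus $A_0=A$ and $A_n=Z$. With $W_j=A_j+t^{-1}(A_{j-1}-A_j)$ we have

$$A_{j-1}=(1-t)A_j+tW_j,\qquad \operatorname{rank}(W_j-A_j)\le1.$$

Therefore

$$\nu=(1-t)^n\delta_Z+\sum_{j=1}^nt(1-t)^{j-1}\mu_{W_j}$$

is a laminate of finite order with barycenter $A$.

Since $|W_j-A|\le2d/t$, we have $\langle W_j\rangle\le(2C_0+7)\langle A\rangle$. Every $X\in\operatorname{supp}\mu_{W_j}$ thus satisfies

$$\langle X\rangle\le C_1\langle A\rangle,\qquad \operatorname{dist}(X,K)\le\theta C_1\langle A\rangle.$$

Using $e(Z)=0$, $t\langle A\rangle^q\le e(A)$ and $d\le C_1\langle A\rangle$, we obtain

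$$\int e\,d\nu\le nt\theta C_1^q\langle A\rangle^q\le\tfrac14e(A),$$

$$\int|X-A|^q\,d\nu\le d^q+nt(2C_1)^q\langle A\rangle^q\le C_2\,e(A).\qquad\square$$

### 3.2. Exact solutions

**Lemma 3.3.** *Let $U\in L^q(\Omega;\mathbb R^{N\times n})$, $\alpha\in(0,1)$ and $\varepsilon>0$. There is a Lipschitz map $\varphi$ with compact support in $\Omega$ such that*

$$\|\varphi\|_{C^\alpha(\mathbb R^n)}\le\varepsilon,\qquad \mathcal E(U+\nabla\varphi)\le\tfrac12\mathcal E(U),\qquad \int_\Omega|\nabla\varphi|^q\le2C_2\,\mathcal E(U).$$

*Proof.* We may assume $\mathcal E(U)>0$. Given $\eta\in(0,1)$, choose finitely many disjoint open cubes $Q_i\Subset\Omega$ and a step function $V=\sum_iA_i\mathbf 1_{Q_i}$ with

$$\Big|\Omega\setminus\bigcup_iQ_i\Big|<\eta,\qquad \|U-V\|_{L^q}<\eta.$$

Apply Lemmas 3.2 and 2.1 on each $Q_i$. This gives a Lipschitz map $\varphi$, vanishing outside these cubes, with

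$$\mathcal E(V+\nabla\varphi)\le\tfrac14\mathcal E(V)+(1+e(0))\eta,\qquad \int_\Omega|\nabla\varphi|^q\le C_2\,\mathcal E(V)+\eta.$$

Now divide each $Q_i$ into $l^n$ congruent cubes, and put a rescaled copy of $\varphi|_{Q_i}$ on each. This preserves both inequalities and the Lipschitz constant, and divides $\|\varphi\|_\infty$ by $l$. For large $l$ we get $\|\varphi\|_{C^\alpha}\le\varepsilon$.

The functions $V$ and $\nabla\varphi$ are bounded in $L^q$ independently of $\eta$. Replacing $V$ by $U$ therefore changes the values of $\mathcal E$ above by $O(\eta)$. It remains to take $\eta$ small. $\square$

*Proof of Theorem 3.1.* Put $u_0=v$ and $u_k=u_{k-1}+\varphi_k$, where $\varphi_k$ is given by Lemma 3.3 for $U=\nabla u_{k-1}$ and $2^{-k}\varepsilon$. Then

$$\mathcal E(\nabla u_k)\le2^{-k}\mathcal E(\nabla v),\qquad \|\nabla\varphi_k\|_{L^q}^q\le2^{2-k}C_2\,\mathcal E(\nabla v).$$

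Hence $\sum_k\varphi_k$ converges in $W_0^{1,q}$ and in $C^\alpha$. The limit $u=v+\sum_k\varphi_k$ satisfies

$$\|u-v\|_{C^\alpha}\le\varepsilon,\qquad \|\nabla u-\nabla v\|_{L^q}^q\le C\,\mathcal E(\nabla v),\qquad \mathcal E(\nabla u)=0.$$

Since $K$ is closed, these facts and (3.1) give (1.3). $\square$

## 4. Proof of the flexibility results

### 4.1. The three stages and the proof of Theorem 1.3

We distinguish three cases:

- (a) $p>2$;
- (b) $p=2$ and $(n,N)\ne(2,2)$;
- (c) $p<2$, or $n=N=p=2$.

We call a function *admissible* if it is polyconvex in cases (a) and (b), or quasiconvex in case (c).

Let $r=2$ in case (b), and $r=1$ otherwise. Choose unit vectors $a_0,\dots,a_r\in\mathbb R^r$ with

$$\sum_ia_i=0,\qquad a_i\cdot a_j=-1/r\quad(i\ne j).$$

If $N\ge r+1$, define $P:\mathbb R^r\times\mathbb R\to\mathbb R^{N\times n}$ and $m:\mathbb R^{N\times n}\to\mathbb R^r$ by

$$P(z,t)=\sum_{l=1}^rz_l\,e_l\otimes e_1+t\,e_{r+1}\otimes e_2,\qquad m_l(X)=X_{l,1}X_{r+1,2}-X_{l,2}X_{r+1,1}.$$

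Otherwise $n\ge r+1$, and we exchange the roles of rows and columns. In either case $P$ is a linear isometry, $P(z,0)$ and $P(0,t)$ have rank at most one, and

$$m(P(z,t))=tz,\qquad |m(X)|\le|X|^2.\tag{4.1}$$

Set $Y_i=P(a_i,1)$. The uniform measure on $Y_0,\dots,Y_r$ is a laminate of finite order with barycenter $P(0,1)$.

**Proposition 4.1 (Stage 1).** *There are $\rho_0\in(0,\frac12]$, $t_0\in(0,1)$ and $\delta_0\in(0,\rho_0/8]$ such that, for every $\delta\in(0,\delta_0]$, there is an admissible function $g$ with $|g|\le C\langle\cdot\rangle^p$ satisfying:*

1. *$g$ has strict local minimum points $X_0,\dots,X_r$ with $|X_i-Y_i|\le2\delta$ and $g(X_i)\ge\frac34$;*
2. *$g(Y)<0$ for $|Y|\le\rho_0$;*
3. *$|t|^pg(Y/t)\le\frac58$ whenever $0<|t|\le t_0$ and $|Y-Y_i|\le\rho_0$ for some $i$.*

**Proposition 4.2 (Stage 2).** *There are $C_0,\Lambda>1$, depending only on $n,N,p$, such that the following holds for every $\theta\in(0,1]$. There are $\eta,\rho>0$ and an admissible function $G\ge0$ with*

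$$G(\Lambda X)=\Lambda^pG(X),\tag{4.2}$$

*such that every continuous $F$ with $|F-G|\le\eta\langle\cdot\rangle^p$ admits a locally finite $(C_0,\theta)$-net $K$ satisfying*

$$F(X)\ge F(Z)\qquad\text{whenever }Z\in K,\ |X-Z|\le\rho.$$

**Proposition 4.3 (Stage 3).** *Let $G\ge0$ be admissible and satisfy (4.2) for some $\Lambda>1$. For every $\eta>0$ there is a real-analytic function $F$ of $p$-growth such that $|F-G|\le\eta\langle\cdot\rangle^p$ and $F-\frac\eta4\langle\cdot\rangle^p$ is admissible.*

It is essential that $C_0$ in Proposition 4.2 does not depend on $\theta$.

*Proof of Theorem 1.3.* Take $C_0$ from Proposition 4.2, and then $\theta$ from Theorem 3.1. Proposition 4.2 gives $G,\eta,\rho$, and Proposition 4.3 gives $F$. Apply Theorem 3.1 to the net $K$ associated with $F$. $\square$

*Proof of Corollary 1.4.* For a ball $B\Subset\Omega$ with rational center and radius, and for $l\ge1$, let $\|\cdot\|_{B,l}$ be the norm of

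- $L^{nq/(n-q)+1/l}(B)$ if $q<n$;
- $L^\infty(B)$ if $q=n$;
- $C^{\alpha_l}(\overline B)$ if $q>n$, where $\alpha_l<1$ decreases strictly to $1-n/q$.

For each integer $k$, the set $\{w\in v_0+W_0^{1,q}:\|w\|_{B,l}\le k\}$ is closed. It has empty interior, because $W_0^{1,q}(B)$ contains maps for which this norm is infinite. By Baire's theorem there is $v\in v_0+W_0^{1,q}$ for which all these norms are infinite.

Apply Theorem 1.3 to $v$, with $\alpha=\alpha_1$ if $q>n$. All the norms of $u-v$ are finite, so all the norms of $u$ are infinite. Both assertions follow, the first by the Sobolev embedding theorem. $\square$

### 4.2. Stage 1: Proof of Proposition 4.1

In cases (a) and (b) put $h_i(X)=-a_i\cdot m(X)$. In case (c), Lemma A.1 gives a quasiconvex function $h_i$ with $|h_i|\le C\langle\cdot\rangle$ which equals $-a_i\cdot m(X)$ for $|X|\le4$. These functions do not depend on $\delta$.

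For $0\le\delta\le\frac1{16}$ and $i=0,\dots,r$ define

$$\tau_i=1+i\delta,\qquad X_i=P(a_i,\tau_i),\qquad c_i=\frac34+\frac{r+1}{2r}(\tau_i^2-1),$$

$$g_i(X)=c_i+\tau_ih_i(X-X_i)+\frac{\delta^2}8|X-X_i|,\qquad g=\max_ig_i.$$

The function $g$ is admissible. Uniformly in $\delta$,

$$|g|\le C\langle\cdot\rangle^2\ \text{ in cases (a), (b)},\qquad |g|\le C\langle\cdot\rangle\ \text{ in case (c)}.\tag{4.3}$$

In particular, $|g|\le C\langle\cdot\rangle^p$.

**The local minima.** Let $\delta>0$ and $i\ne j$. Since $|X_j-X_i|\le3$, (4.1) gives

$$h_i(X_j-X_i)=-a_i\cdot(a_j-a_i)(\tau_j-\tau_i)=\frac{r+1}r(\tau_j-\tau_i).$$

Consequently

$$g_j(X_j)-g_i(X_j)=\frac{r+1}{2r}(\tau_j-\tau_i)^2-\frac{\delta^2}8|X_j-X_i|\ge\frac34\delta^2-\frac38\delta^2>0.$$

Thus $g=g_j$ near $X_j$, and $g(X_j)=c_j\ge\frac34$. For $X\ne X_j$ close to $X_j$,

$$g(X)-g(X_j)\ge\frac{\delta^2}8|X-X_j|-\tau_j|X-X_j|^2>0.$$

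This proves assertion 1.

**The origin.** The function $g$ is jointly continuous in $(\delta,X)$. For $\delta=0$ we have $g_i(0)=\frac34-a_i\cdot a_i=-\frac14$. This gives assertion 2 for all sufficiently small $\rho_0$ and $\delta_0$.

**The tails.** In cases (a) and (c), assertion 3 follows from (4.3). Indeed, for $|Y|\le2$ and $|t|\le1$, its left side is at most $C|t|^{p-2}$ or $C|t|^{p-1}$ respectively. In case (b),

$$t^2g_i(Y/t)=t^2c_i-\tau_i\,a_i\cdot m(Y-tX_i)+\frac{\delta^2}8|t|\,|Y-tX_i|.$$

The right side is continuous in $(\delta,t,Y)$. At $(0,0,Y_j)$ it equals $-a_i\cdot a_j\le\frac12$. Assertion 3 therefore holds once $\rho_0,t_0,\delta_0$ are small. $\square$

### 4.3. Stage 2: Proof of Proposition 4.2

**Step 1. The scales.** Let $E_1,\dots,E_M$, where $M=2^{nN}$, be the matrices with all entries in $\{-1,1\}$. Fix $\lambda$ with

$$\lambda^{-1}\le t_0,\qquad \sqrt{nN}\,\lambda^{-1}\le\rho_0/4.$$

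Put $\Lambda=\lambda^{2M}$ and $C_0=2\Lambda^2$. Given $\theta$, let $g$ be the function from Proposition 4.1 with

$$\delta=\min\{\delta_0,\ \theta/(3\Lambda^2)\}.$$

Each integer $k$ has a unique representation as $2Mj+2b-1$ or $2Mj+2b$, with $j\in\mathbb Z$ and $1\le b\le M$. Define

$$T_k=\Lambda^jE_b,\qquad S_k(Y)=T_k+(-\lambda)^kY.$$

Then

$$|T_k|\le\sqrt{nN}\,\lambda^{k-1}\le\tfrac14\rho_0\lambda^k,\qquad S_{k+2M}=\Lambda S_k.\tag{4.4}$$

Set

$$G(X)=\max\Big\{0,\ \sup_{k\in\mathbb Z}\lambda^{pk}g\big(S_k^{-1}(X)\big)\Big\}.$$

If $\rho_0\lambda^k\ge2|X|$, then $|S_k^{-1}(X)|\le\rho_0$, so the $k$-th term is negative. Every other term is at most $C(\lambda^k+|X|)^p\le C'|X|^p$. Hence $G$ is finite and admissible. Identity (4.2) follows from (4.4).

**Step 2. Different scales do not interfere.** We claim that

$$\lambda^{p(l-k)}g\big(S_l^{-1}S_k(Y)\big)\le\tfrac58\qquad\text{if }l\ne k\text{ and }|Y-Y_i|\le\rho_0/2.\tag{4.5}$$

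Here $|Y|\le2$, and

$$S_l^{-1}S_k(Y)=(-\lambda)^{k-l}Y+(-\lambda)^{-l}(T_k-T_l).$$

If $l>k$, this matrix has norm at most $2/\lambda+\rho_0/2\le\rho_0$, and $g$ is negative there. If $l<k$, it equals $Y'/t$, where

$$t=(-\lambda)^{l-k},\qquad Y'=Y+(-\lambda)^{-k}(T_k-T_l).$$

Since $|t|\le t_0$ and $|Y'-Y_i|\le\rho_0$, assertion 3 of Proposition 4.1 applies. This proves (4.5).

Choose $\rho\in(0,\delta]$ such that $g(Y)>g(X_i)$ for $0<|Y-X_i|\le2\rho$ and all $i$. On these balls $g\ge\frac34$ and $|Y-Y_i|\le4\delta\le\rho_0/2$. By (4.5),

$$\lambda^{-pk}G(S_k(Y))=g(Y)\qquad\text{for }|Y-X_i|\le2\rho,\ k\in\mathbb Z.\tag{4.6}$$

**Step 3. Persistence of the minima.** Choose $\eta>0$ with

$$2\cdot4^p\eta<\min_i\ \min_{\rho\le|Y-X_i|\le2\rho}\big(g(Y)-g(X_i)\big).$$

Let $F$ be continuous with $|F-G|\le\eta\langle\cdot\rangle^p$. For $k\ge1$ and $|Y-X_i|\le2\rho$ we have $\langle S_k(Y)\rangle\le4\lambda^k$. Thus (4.6) gives

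$$\big|\lambda^{-pk}F(S_k(Y))-g(Y)\big|\le4^p\eta.$$

The minimum of $F$ on $S_k(\overline B_{2\rho}(X_i))$ is therefore attained at some $Z_{k,i}\in S_k(B_\rho(X_i))$. This point minimizes $F$ on $\overline B_\rho(Z_{k,i})$, and

$$|Z_{k,i}-S_k(Y_i)|\le3\delta\lambda^k.\tag{4.7}$$

As $|Y_i|=\sqrt2$, (4.4) and (4.7) imply $|Z_{k,i}|\ge\lambda^k$. Hence

$$K=\{Z_{k,i}:k\ge1,\ 0\le i\le r\}$$

is locally finite.

**Step 4. The set $K$ is a net.** Given $A$, let $j\ge0$ be the least integer with $\Lambda^j\ge\langle A\rangle$. Then $\Lambda^j\le\Lambda\langle A\rangle$. We split $\delta_A$ in three rounds.

1. Splitting one entry at a time gives a laminate supported on the matrices $\Lambda^jE_b$.
2. Put $k=2Mj+2b$. The matrix $\Lambda^jE_b$ lies on the rank-one segment with endpoints
$$S_{k-1}(P(0,1))=\Lambda^jE_b-\lambda^{k-1}P(0,1),\qquad S_k(P(0,1))=\Lambda^jE_b+\lambda^kP(0,1).$$
Split it into these endpoints.
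3. Split each resulting matrix $S_l(P(0,1))$ into $S_l(Y_0),\dots,S_l(Y_r)$.

The laminate $\mu_A$ so obtained is supported on matrices $S_l(Y_i)$ with $l\ge1$ and $\lambda^l\le\Lambda^{j+1}\le\Lambda^2\langle A\rangle$. By (4.4) and (4.7),

$$|S_l(Y_i)|\le2\lambda^l\le C_0\langle A\rangle,\qquad \operatorname{dist}(S_l(Y_i),K)\le3\delta\Lambda^2\langle A\rangle\le\theta\langle A\rangle.\qquad\square$$

### 4.4. Stage 3: Proof of Proposition 4.3

A single mollification does not give the bound on $D^2F$ in (1.1). We therefore mollify at every scale and join the results by the standard regularized maximum.

**Step 1. Mollification at each scale.** Since $G$ is locally Lipschitz, (4.2) gives $|DG(X)|\le C|X|^{p-1}$ almost everywhere. Let $\kappa>0$. Convolution with a sufficiently concentrated nonnegative mollifier gives a smooth admissible function $\widetilde G=G+\kappa w$ with

$$|w(Y)|\le\langle Y\rangle^{p-1}\ \text{ for all }Y,\qquad |w(Y)|\le1\ \text{ for }|Y|\le7\Lambda.$$

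For $k\in\mathbb Z$ and $\zeta\in[-1,1]$, write $Y=\Lambda^{-k}X$ and define

$$H_k(X,\zeta)=\Lambda^{pk}\Big(\widetilde G(Y)+\kappa\big(\langle Y\rangle-4+\zeta\big)\Big).$$

This function is smooth and admissible in $X$. By (4.2),

$$H_k(X,\zeta)-G(X)=\kappa\Lambda^{pk}\big(w(Y)+\langle Y\rangle-4+\zeta\big).$$

For all $\zeta\in[-1,1]$ it follows that

$$H_k-G\le-\tfrac12\kappa\Lambda^{pk}\qquad\text{if }|Y|\le1,\tag{4.8}$$

$$H_k-G\ge\kappa(7\Lambda)^{-p}|X|^p\qquad\text{if }7\le|Y|\le7\Lambda,\tag{4.9}$$

$$H_k-G\le\kappa|X|^p\,\frac{\langle Y\rangle^{p-1}+\langle Y\rangle}{|Y|^p}\qquad\text{if }Y\ne0.\tag{4.10}$$

As $p>1$, there is $R_0>7\Lambda$ such that the fraction in (4.10) is less than $(7\Lambda)^{-p}$ for $|Y|\ge R_0$.

**Step 2. The regularized maximum.** Let $\zeta_0,\zeta_1,\dots$ be independent random variables with a common smooth density supported in $[-1,1]$. Put

$$\Phi(X)=\mathbb E\Big[\sup_{k\ge0}H_k(X,\zeta_k)\Big].$$

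By (4.8), $H_k\to-\infty$ as $k\to\infty$, uniformly in $\zeta$ and in $X$ from a bounded set. On such a set only the indices up to some fixed $J$ matter. There $\Phi$ is a mollification of the maximum function on $\mathbb R^{J+1}$, evaluated at $(H_0(X,0),\dots,H_J(X,0))$. Hence $\Phi$ is smooth. It is admissible, being an average of suprema of admissible functions.

If $|X|\ge7$, then (4.9) applies for some $k\ge0$. If $|X|\ge R_0$, this term exceeds $H_{-1}(X,\zeta)$ for every $\zeta$, by (4.10). Since $H_k(\Lambda X,\zeta)=\Lambda^pH_{k-1}(X,\zeta)$, we conclude that

$$\Phi(\Lambda X)=\Lambda^p\Phi(X)\qquad\text{for }|X|\ge R_0.$$

Together with smoothness, this gives $|D^j\Phi|\le C\langle\cdot\rangle^{p-j}$ for $j\le2$.

By (4.8) and (4.10), $\Phi-G\le C(p)\kappa|X|^p$. By (4.9), $\Phi\ge G$ for $|X|\ge7$. For $|X|\le7$, the term $k=0$ gives $\Phi\ge G-5\kappa$. We can thus choose $\kappa$ so that $|\Phi-G|\le\frac\eta8\langle\cdot\rangle^p$.

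**Step 3. Analyticity.** Whitney's theorem [Wh] approximates a smooth function and its first two derivatives by a real-analytic function, within any positive continuous error function. For $\varepsilon\in(0,\eta/8]$ it yields a real-analytic function

$$F=\Phi+\tfrac\eta2\langle\cdot\rangle^p+\psi,\qquad |D^j\psi|\le\varepsilon\langle\cdot\rangle^{-1}\quad(j\le2).$$

The Hessian of $\langle\cdot\rangle^p$ is at least $p\min\{1,p-1\}\langle\cdot\rangle^{p-2}\,\mathrm{Id}$. For small $\varepsilon$, the function $\frac\eta4\langle\cdot\rangle^p+\psi$ is therefore convex, and $F-\frac\eta4\langle\cdot\rangle^p$ is admissible. Finally,

$$G+\tfrac\eta4\langle\cdot\rangle^p\le F\le G+\eta\langle\cdot\rangle^p.$$

Since $G\ge0$, the function $F$ satisfies (1.1). $\square$

## 5. Proof of the regularity results

### 5.1. A coercivity criterion

The following proposition is the classical hole-filling argument. The work in Theorem 1.5 lies in verifying its hypothesis.

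**Proposition 5.1.** *Let $F$ satisfy (1.1). Suppose there are $\gamma>0$ and $C_*\ge0$ such that*

$$\int_BDF(\nabla\varphi):\nabla\varphi\ge\gamma\int_B|\nabla\varphi|^p-C_*|B|\tag{5.1}$$

*for every ball $B$ and every $\varphi\in W_0^{1,p}(B;\mathbb R^N)$. Then every extremal belongs to $W^{1,\bar p}_{\rm loc}$ for some $\bar p=\bar p(n,N,p,L/\gamma)>p$.*

*Proof.* Let $u$ be an extremal and let $\bar u$ be its mean over a ball $B_R\Subset\Omega$. For $R/2\le t_1<t_2\le R$, take a cutoff $\chi\in C_c^\infty(B_{t_2};[0,1])$ with $\chi=1$ on $B_{t_1}$ and $|\nabla\chi|\le2/(t_2-t_1)$. Put $\varphi=\chi(u-\bar u)$. By (5.1) and (1.2),

$$\gamma\int_{B_{t_1}}|\nabla u|^p\le\int_{B_{t_2}\setminus B_{t_1}}\big(DF(\nabla\varphi)-DF(\nabla u)\big):\nabla\varphi+C_*|B_R|.$$

Let $c^p=1+C_*/\gamma$. With $C=C(p,L/\gamma)$ we obtain

$$\int_{B_{t_1}}|\nabla u|^p\le C\int_{B_{t_2}\setminus B_{t_1}}|\nabla u|^p+C\int_{B_R}\Big(\frac{|u-\bar u|^p}{(t_2-t_1)^p}+c^p\Big).$$

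Add $C\int_{B_{t_1}}|\nabla u|^p$ to both sides and apply the iteration lemma [Gi, Lemma 6.1]. This gives the Caccioppoli inequality

$$\int_{B_{R/2}}|\nabla u|^p\le C\int_{B_R}\big(R^{-p}|u-\bar u|^p+c^p\big).$$

Put $f=|\nabla u|+c$ and $p_*=\max\{1,np/(n+p)\}<p$. By the Sobolev–Poincaré inequality,

$$\Big(\frac1{|B_{R/2}|}\int_{B_{R/2}}f^p\Big)^{1/p}\le C\Big(\frac1{|B_R|}\int_{B_R}f^{p_*}\Big)^{1/p_*}$$

with $C=C(n,N,p,L/\gamma)$. By Gehring's lemma [Gi, Theorem 6.6], such a reverse Hölder inequality implies $f\in L^{\bar p}_{\rm loc}$ for some $\bar p>p$ depending only on $n,p,C$. $\square$

### 5.2. Proof of Theorem 1.5

**Case 1.** The function $G=F-\gamma\langle\cdot\rangle^2$ is polyconvex and differentiable. For each $X$ there is therefore $d(X)\in\mathbb R$ with

$$G(Y)\ge G(X)+DG(X):(Y-X)+d(X)\det(Y-X)\qquad\text{for all }Y.\tag{5.2}$$

Consider

$$I=\Big\{d\in\mathbb R:\ \liminf_{|Y|\to\infty}\frac{G(Y)-d\det Y}{|Y|^2}\ge0\Big\}.$$

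This set is closed and convex. By (5.2) it contains every $d(X)$. Testing with multiples of $\operatorname{diag}(\pm1,1)$ shows that $I\subset[-2L,2L]$. Hence $I=[d_-,d_+]$. There is a constant $C$ such that

$$G(X)\ge d\det X-\gamma|X|^2-C\qquad\text{for all }X\tag{5.3}$$

holds for $d=d_\pm$, and therefore for all $d\in I$.

An interval is symmetric about its midpoint. We may thus use (5.3) with $d=d_++d_--d(X)$. Taking $Y=0$ in (5.2), we get

$$DG(X):X\ge G(X)+d(X)\det X-G(0)\ge(d_++d_-)\det X-\gamma|X|^2-C-G(0).$$

Consequently

$$DF(X):X\ge\gamma|X|^2+(d_++d_-)\det X-C_*.$$

The coefficient of the determinant no longer depends on $X$. Since $\int_B\det\nabla\varphi=0$ for $\varphi\in W^{1,2}_0(B;\mathbb R^2)$, inequality (5.1) follows.

**Case 2.** For $|X|=1$ and $\tau\ge0$, let $f_X(\tau)=e^{-p\tau}F(e^\tau X)$. By (1.1), these functions are uniformly Lipschitz in $X$, and $|f_X''|\le C$. Their assumed convergence as $\tau\to\infty$ is therefore uniform in $X$. For every $h>0$,

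$$|f_X'(\tau)|\le h^{-1}|f_X(\tau+h)-f_X(\tau)|+Ch.$$

Hence $f_X'(\tau)\to0$ uniformly in $X$. In other words, $DF(X):X=pF(X)+o(|X|^p)$ as $|X|\to\infty$. Thus

$$DF(X):X\ge pF(X)-(p-1)\gamma|X|^p-C\qquad\text{for all }X.$$

Quasiconvexity of $F-\gamma\langle\cdot\rangle^p$ at the origin gives, by density and (1.1),

$$\int_BF(\nabla\varphi)\ge\gamma\int_B|\nabla\varphi|^p+(F(0)-\gamma)|B|\qquad\text{for }\varphi\in W_0^{1,p}(B;\mathbb R^N).$$

The last two inequalities imply (5.1).

In both cases Proposition 5.1 completes the proof. $\square$

**Remark 5.2.** With more rows or columns, $I$ becomes a convex set of higher dimension and need not have a center of symmetry. The triangle $a_0,a_1,a_2$ in Section 4 exploits this.

*Proof of Corollary 1.6.* The negative statements follow from Theorem 1.3 and Corollary 1.4 with $q=s=p$. The case $n=N=p=2$ is Theorem 1.5.

If $p<2$, a polyconvex function of $p$-growth is convex [Da, Corollary 5.9]. Then $DF(X):X\ge F(X)-F(0)\ge L^{-1}|X|^p-L$, and Proposition 5.1 applies. $\square$

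## Appendix A. Quasiconvex extensions of linear growth

The lemma below is proved by Zhang's method [Zh]. Related modifications of quasiconvex functions outside a ball appear in [CK].

We use Lipschitz truncation in the following form [AF], [Zh]. Let $\varphi:\mathbb R^n\to\mathbb R^N$ be Lipschitz with compact support, and let $t>0$. Then there is a Lipschitz map $\psi$ with

$$|\nabla\psi|\le Ct,\qquad |\{\psi\ne\varphi\}|\le\frac Ct\int_{\{|\nabla\varphi|>t\}}|\nabla\varphi|,\qquad C=C(n,N).\tag{A.1}$$

**Lemma A.1.** *Let $h$ be a linear combination of $2\times2$ minors, and let $R>0$. There is a quasiconvex function $\tilde h$ with $|\tilde h|\le C\langle\cdot\rangle$ and $\tilde h(X)=h(X)$ for $|X|\le R$.*

*Proof.* Let $\chi$ be continuous and compactly supported, with $\chi=1$ on $\overline B_{5R}$. For $\Gamma>0$ put

$$f(X)=\chi(X)h(X)+\Gamma(|X|-R)^+,\qquad \tilde h(A)=\inf_\varphi\int_Qf(A+\nabla\varphi).$$

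The infimum is over Lipschitz maps vanishing outside the unit cube $Q$. By Dacorogna's formula [Da, Theorem 6.9], $\tilde h$ is quasiconvex. Clearly $\min(\chi h)\le\tilde h\le f$, and $f=h$ on $\overline B_R$. It remains to show that $\tilde h(A)\ge h(A)$ for $|A|\le R$ when $\Gamma$ is large. The constants below do not depend on $A$, $\varphi$ or $\Gamma$.

Given $\varphi$, let $S=\{|\nabla\varphi|>4R\}$. Outside $S$,

$$f(A+\nabla\varphi)\ge h(A)+Dh(A):\nabla\varphi+h(\nabla\varphi).$$

On $S$ we have $|A+\nabla\varphi|-R\ge\frac12|\nabla\varphi|$. Since $\int_Q\nabla\varphi=0$, it follows that

$$\int_Qf(A+\nabla\varphi)-h(A)\ge\int_{\mathbb R^n\setminus S}h(\nabla\varphi)+\Big(\frac\Gamma2-C\Big)\int_S|\nabla\varphi|.\tag{A.2}$$

Take $\psi$ from (A.1) with $t=4R$. It is Lipschitz and vanishes outside a set of finite measure. Hence it is bounded and belongs to $W^{1,2}(\mathbb R^n;\mathbb R^N)$, so $\int_{\mathbb R^n}h(\nabla\psi)=0$.

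The functions $h(\nabla\psi)$ and $\mathbf 1_{\mathbb R^n\setminus S}\,h(\nabla\varphi)$ are bounded by $C$. They agree almost everywhere outside $S\cup\{\psi\ne\varphi\}$, a set of measure at most $C\int_S|\nabla\varphi|$. Therefore

$$\Big|\int_{\mathbb R^n\setminus S}h(\nabla\varphi)\Big|\le C\int_S|\nabla\varphi|.$$

For large $\Gamma$ the right side of (A.2) is nonnegative. $\square$
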